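\documentclass[12pt]{article}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{facts}[thm]{Facts}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{questalpha}[thmalpha]{Question}
\newtheorem{coralpha}[thmalpha]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\jw}[1]{f^{(#1)}}
\newcommand{\TL}{\mathcal{TL}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbZ}{\mathbb{Z}}
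\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}
\title{The quantum groups between $U_N$ and $U_N^+$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the compact quantum groups between the unitary group $U_N$ and the free unitary quantum group $U_N^+$, for every $N\geq 2$.
We prove that all of them are easy, so they are indexed by the positive integers and the additive subsemigroups of $\bbN_0$.
The method is to read a shortest unexpected relation as a crossing, and then to spread this crossing over a whole tensor subcategory.
We also find all quantum groups between $SU_N$ and $U_N^+$, and for $N\geq 3$, all quantum subgroups which generate $U_N^+$ together with $U_N$.
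\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Wang defined the free unitary quantum group $U_N^+$ by removing commutativity from the coordinate algebra of $U_N$ \cite{Wan95}.
Its Hopf $*$-algebra is generated by the entries of an $N\times N$ matrix $u$, subject only to the condition that $u$ and $\bar u$ are unitary.
Banica worked out its representation theory in \cite{Ban97}.
In diagrammatic terms, the intertwiners of $U_N$ are spanned by all oriented pairings, and those of $U_N^+$ are spanned by the non-crossing ones.

There are many quantum groups $G$ with
$$
U_N\subseteq G\subseteq U_N^+.
$$
The first examples came from imposing $ab^*c=cb^*a$ \cite{BDD11} or $abc=cba$ \cite{BDV13} on the entries of $u$, and Banica and Bichon found more in \cite{BB17a,BB17b}.
All of these are \underline{easy} \cite{BS09,TW17}, meaning that their intertwiner spaces are spanned by pairings.
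Two articles of Mang and Weber \cite{MW20,MW21} classify the categories of oriented pairings, and hence the easy quantum groups in this interval.
There is one series $\cS_w$ indexed by the integers $w\geq 1$, and a second series $\cI_D$ indexed by the subsemigroups $D$ of $\bbN_0=\{0,1,2,\dots\}$.

An intertwiner of a general $G$ is a linear combination of pairings, and the individual terms need not be intertwiners.
Thus the combinatorial classification leaves the following question open.

\begin{questalpha}\label{quest:Main}
What are all the compact quantum groups between $U_N$ and $U_N^+$? Are they all easy?
\end{questalpha}

If $U_N$ is replaced by the symmetric group, there are non-easy examples \cite{GW20}.
The closest positive results we know concern particular inclusions.
Banica, Bichon, Collins, and Curran proved that nothing lies between $O_N$ and its half-liberation \cite{BBCC13}, and Chirvasitu proved that $U_N$ and $U_{N-1}^+$ generate $U_N^+$ for $N\geq 3$ \cite{Chi20}.
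To our knowledge, Question \ref{quest:Main} has not been answered for any $N\geq 2$.
We answer it for all $N$.

\begin{thmalpha}\label{thm:Main}
For $N\geq 2$, every compact quantum group between $U_N$ and $U_N^+$ is easy.
When $N\geq 3$, these quantum groups correspond bijectively to the categories $\cS_w$ and $\cI_D$.
When $N=2$, they correspond bijectively to the $\cS_w$ and the $\cI_D$ with $0\notin D$.
\end{thmalpha}

One step of the proof resembles an idea which Liu and Penneys used for $3^G$ subfactors \cite{LP15}.
They pass to an auxiliary planar algebra in which each invertible object $g$ comes with a crossing $g\rho\cong \rho g^{-1}$.
These crossings can be composed, and they carry a single known relation to a whole orbit of relations.

In our situation, one should picture $u$ as a product $vg$ with $g$ invertible, so that conjugation by $g$ produces copies $\cA_i$, $i\in\bbZ$, of the category generated by $u\bar u$.
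Most of these copies cannot be seen in $\Rep(G)$, so in Section \ref{sec:Regions} we build a 2-category in which they appear.
If $G$ is not easy, a shortest extra relation takes the form of a crossing
$$
x\,a\cong a\,x' \qquad (x\in\cA_i,\ x'\in \cA_j),
$$
where $a$ is a word in simple objects.
The category $\cA_i$ now plays the role of the group in \cite{LP15}.
Since it has no proper non-trivial tensor subcategories, one crossing gives a crossing for every $x\in \cA_i$.
By rotating these, we show in Section \ref{sec:Crossings} that $a$ has at most one letter, and then that the extra relation is a pairing after all.
The argument needs to know $\cA_0$ in advance, and we determine it by a Casimir estimate in Section \ref{sec:OneLevel}.

We give two applications.
The first contains Chirvasitu's theorem as a special case.

\begin{coralpha}\label{cor:Generation}
Let $N\geq 3$, and let $H$ be any closed quantum subgroup of $U_N^+$.
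Then $H$ and $U_N$ generate $U_N^+$ if and only if neither of the relations
$$
ab^*c=cb^*a,
\qquad\qquad
(ab^*)(c^*d)=(c^*d)(ab^*)
$$
holds identically on the entries of the fundamental representation of $H$.
\end{coralpha}

For the second, let $\Delta_w$ be the unique one dimensional subrepresentation of $u^{\otimes Nw}$ for the easy quantum group of $\cS_w$.
When $w=1$, this is the determinant of $U_N$.

\begin{thmalpha}\label{thm:SU}
Suppose $N\geq 2$ and $SU_N\subseteq G\subseteq U_N^+$.
If $G$ does not contain $U_N$, then for some $w,n\geq 1$, it is the subgroup of the easy quantum group of $\cS_w$ defined by $\Delta_w^n=1$.
\end{thmalpha}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Acknowledgements}

This article borrows several ideas.
The analysis of a shortest relation between alternating words goes back to Bisch and Haagerup, and was developed for Fibonacci objects in \cite{Liu15,IMP16,HL26}.
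Edie-Michell studied a generator through its conjugates by an invertible object in \cite{EM19}.
Our reduced words are those of graph products \cite{CF17}.
The treatment of $\cS_w$ follows the cyclic models of \cite{BDV13,BB17a}.
The function $\psi_k$ in Lemma \ref{lem:TLCorrelations} is known from central L\'evy processes on $O_N^+$ \cite{CFK14}, and Lemma \ref{lem:LengthOne} resembles the propagation of conserved charges through dual-unitary gates \cite{BKP20}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Intermediate quantum groups and pairings}

Fix $N\geq 2$, and let $V=\bbC^N$ with orthonormal basis $e_1,\dots,e_N$.

\begin{defn}
A \underline{standard path} $\alpha$ is a finite sequence of the symbols $u$ and $\bar u$, which we view as a walk on $\bbZ$ starting at $0$.
Each $u$ is a step up, and each $\bar u$ is a step down.
A step between $i$ and $i+1$, in either direction, has \underline{level} $i$.
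We call $\alpha$ a \underline{loop} if it ends where it starts, and we write $\bar\alpha$ for the reversed path.
The space $V^\alpha$ is the tensor product with one leg $V$ for each step up and one leg $\overline V$ for each step down.
\end{defn}

By Woronowicz's Tannaka-Krein duality \cite{Wor88}, a closed quantum subgroup $G\subseteq U_N^+$ is the same thing as a family of subspaces $\Hom_G(\alpha,\beta)\subseteq \Hom(V^\alpha,V^\beta)$ which contains the identities and the cups $\sum_a e_a\otimes \bar e_a$ and $\sum_a \bar e_a\otimes e_a$, and which is closed under composition, tensor product, and adjoint.
This correspondence reverses inclusions.
Bending legs with cups and caps identifies $\Hom_G(\alpha,\beta)$ with the space $\Fix_G(\bar\alpha\beta)$ of fixed vectors.
Note that bending legs merely reindexes the entries of a tensor.

\begin{defn}
A \underline{pairing} $p$ of a loop $\alpha$ is a partition of its steps into blocks, each with one step up and one step down.
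The vector $\xi_p\in V^\alpha$ is the sum of the basis tensors whose labels are constant on the blocks.
A pairing from $\alpha$ to $\beta$ is a pairing of $\bar\alpha\beta$, and in this case we view $\xi_p$ as a map $V^\alpha\to V^\beta$.
A \underline{category of pairings} is a set $\cP$ of pairings which contains the identities and cups, and is closed under juxtaposition, reflection, and composition, where closed strings are erased.
The \underline{easy quantum group} $G_\cP$ has the intertwiner spaces spanned by the $\xi_p$ with $p\in\cP$.
\end{defn}

By Schur-Weyl duality, $U_N$ is the easy quantum group of all pairings.
If $U_N\subseteq G\subseteq U_N^+$, then $\Fix_G(\alpha)=0$ unless $\alpha$ is a loop, and
$$
\cP(G)=\{p \mid \xi_p \text{ is an intertwiner for } G\}
$$
is a category of pairings.
We have $G\subseteq G_{\cP(G)}$, with equality exactly when $G$ is easy.

\begin{thm}[Mang-Weber \cite{MW20,MW21}]\label{thm:MW}
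Every category of pairings appears exactly once in the following list.
\begin{enumerate}[(1)]
\item
For $w\geq 1$, the category $\cS_w$ of pairings in which the two steps of each block have levels congruent modulo $w$.
\item
For a possibly empty subset $D\subseteq \bbN_0$ closed under addition, the category $\cI_D$ of pairings in which the two steps of each block have the same level, and blocks of levels $i,j$ with $|i-j|\in D$ never cross.
\end{enumerate}
\end{thm}

Mang and Weber express differences of levels in terms of color sums and color distances.
The quantum group $U_N^+$ corresponds to $D=\bbN_0$.

Let $p_\times$ be the pairing $\{1,4\},\{2,5\},\{3,6\}$ of $(u\bar u)^3$.
It lies in $\cI_D$ if and only if $0\notin D$.
The other five pairings of this loop are non-crossing.
When $N=2$, the signed sum of all six vectors vanishes since $\Lambda^3V=0$, and so $p_\times\in\cP(G)$ for every $G$.

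\begin{lem}\label{lem:Distinct}
Let $\cP$ be $\cS_w$ or $\cI_D$, where $0\notin D$ if $N=2$.
Then $\cP(G_\cP)=\cP$.
\end{lem}
\begin{proof}
Suppose $p\notin\cP$.
We choose a basis tensor which occurs in $\xi_p$.
If some block of $p$ violates the condition on levels, label it $2$.
Otherwise, $p$ has two blocks which cross but are not allowed to.
If their levels differ, label both $2$.
If their levels agree, then $0\in D$ and $N\geq 3$, and we label them $2$ and $3$.
Label all remaining steps $1$.
In each case, if this basis tensor occurred in $\xi_q$ for some $q\in \cP$, then $q$ would contain the offending block or blocks.
Hence $\xi_p$ is not in the span of the $\xi_q$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{The periodic case}

\begin{prop}\label{prop:Periodic}
If $U_N\subseteq G\subseteq U_N^+$ and $\cP(G)=\cS_w$, then $G$ is easy.
\end{prop}
\begin{proof}
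Let the $r$-th factor of $U_N^w$ act on the legs whose level is congruent to $r$ modulo $w$.
A loop crosses each level equally often in both directions, so it gives a representation of $S^w$, where $S=PU_N$.
Concatenation of loops is the tensor product, and $u^w\bar u^w$ is faithful.
By Schur-Weyl duality, the intertwiners between loops are spanned by $\cS_w$.
Thus on loops, the spaces $\Hom_G$ lie between the intertwiners of $S^w$ and those of its diagonal.
By Tannaka-Krein duality, they are the intertwiners of a closed quantum subgroup $H\subseteq S^w$ which contains the diagonal, and such an $H$ is an ordinary closed subgroup.

Call $r$ and $s$ equivalent if $h_r=h_s$ for all $h\in H$, and keep one coordinate from each class, so that $H\subseteq S^{k}$.
For two distinct coordinates $r,s$, the image of $H$ in $S^2$ properly contains the diagonal.
Since $S$ is a non-abelian simple group, this image is $S^2$.
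So for each $s\neq r$, there are elements of $H$ with $h_s=1$ and $h_r$ arbitrary.
Taking iterated commutators over all $s\neq r$, and using that $S$ is perfect, we see that $H$ contains the $r$-th factor.
Hence $H=S^k$, and by Schur-Weyl duality its fixed vectors are spanned by pairings.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The planar algebra of a single level}\label{sec:OneLevel}

Here we only consider paths which go back and forth along one edge, so that the legs alternate between $V$ and $\overline V$.
Let $\cQ_\bullet$ be a family of spaces of $U_N$-intertwiners between such paths, which contains the identities and cups and is closed under composition, tensor product, and adjoint.
That is, $\cQ_\bullet$ is a shaded planar $*$-subalgebra of the planar algebra of $U_N$.
We write $\cQ_m$ for the space of tensors with $2m$ legs, suppressing the shading, and $\TL_m\subseteq \cQ_m$ for the span of the non-crossing pairings.

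\begin{prop}\label{prop:OneLevel}
If $\xi_{p_\times}\notin \cQ_3$, then $\cQ_\bullet=\TL_\bullet$.
\end{prop}

The hypothesis implies that $N\geq 3$ and $\cQ_k=\TL_k$ for $k\leq 3$.

\begin{assumption}
For the rest of this section, we suppose for contradiction that there is a least $m\geq 4$ with $\cQ_m\neq \TL_m$.
We fix a unit vector $T\in\cQ_m$ orthogonal to $\TL_m$.
\end{assumption}

Capping two cyclically adjacent legs of $T$ gives an element of $\TL_{m-1}$ which is orthogonal to $\TL_{m-1}$, so it gives zero.

Let $\jw{k}$ be the Jones-Wenzl projection on $k$ legs, i.e., the projection onto the common kernel of the caps on adjacent legs.
Its rank is $d_k=C_k(N)$, where $C_0=1$, $C_1=x$, and $C_{k+1}=xC_k-C_{k-1}$.
Since $N\geq 3$, we have $d_{k+1}\geq 2d_k$.
By the choice of $m$,
\begin{equation}\label{eq:Minimal}
\jw{k}\cQ_k\jw{k}=\bbC\jw{k}\qquad\text{for all } k<m.
\end{equation}

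\begin{lem}\label{lem:NotFour}
We have $m\geq 5$.
\end{lem}
\begin{proof}
For signs $\epsilon,\eta$, let $W_\epsilon\subset V\otimes \overline V\otimes V$ and $W_{\epsilon\eta}\subset V\otimes \overline V\otimes V\otimes \overline V$ consist of the tensors which are killed by every contraction of a $V$ leg with a $\overline V$ leg, and which have symmetry $\epsilon$ in the two $V$ legs and $\eta$ in the two $\overline V$ legs.
These are irreducible representations of $U_N$, except that $W_{--}=0$ when $N=3$.
Their dimensions are
\begin{gather*}
\dim W_\pm=\frac{N(N\pm2)(N\mp1)}{2},
\qquad
\dim W_{\pm\pm}=\frac{N^2(N\pm3)(N\mp1)}{4},
\\
\dim W_{+-}=\dim W_{-+}=\frac{(N^2-1)(N^2-4)}{4}.
\end{gather*}
The range of $\jw{3}$ is $W_+\oplus W_-$.
The range of $\jw{4}$ is the multiplicity free sum of the adjoint representation and the $W_{\epsilon\eta}$.

Suppose $m=4$.
Then $T$ and $\jw{4}$ are linearly independent elements of $\jw{4}\cQ_4\jw{4}$, so this algebra contains a projection $P\neq 0,\jw{4}$.
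Replacing $P$ by $\jw{4}-P$ if necessary, the range of $P$ is a sum of some of the $W_{\epsilon\eta}$.
Since $W_{\epsilon\eta}\subset W_\epsilon\otimes \overline V$, tracing out the last leg sends the projection onto $W_{\epsilon\eta}$ to $r_{\epsilon\eta}/2$ times the projection onto $W_\epsilon$, where $r_{\epsilon\eta}=2\dim W_{\epsilon\eta}/\dim W_\epsilon$.
Explicitly,
\begin{align*}
r_{++}&=N+1-\frac{2}{N+2}, & r_{+-}&=N-1-\frac{2}{N},\\
r_{-+}&=N+1-\frac{2}{N}, & r_{--}&=N-1-\frac{2}{N-2}.
\end{align*}
By Equation \eqref{eq:Minimal}, the partial trace of $P$ is a positive multiple of $\jw{3}$.
So one of $r_{++}$, $r_{+-}$, $r_{++}+r_{+-}$ equals one of $r_{-+}$, $r_{--}$, $r_{-+}+r_{--}$.
Since $0\leq r_{--}<r_{+-}<r_{-+}<r_{++}$, the only candidate is $r_{++}=r_{-+}+r_{--}$, which says $r_{--}=4/(N(N+2))$.
But $r_{--}=0$ when $N=3$, and $r_{--}\geq 2$ when $N\geq 4$.
\end{proof}

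\begin{defn}
Let $A$ run over an orthonormal basis of the traceless Hermitian $N\times N$ matrices, with respect to the unnormalized trace $\Tr$.
Then $\sum_A A^2=N-1/N$.
We write $A_j$ for the action of $A$ on the $j$-th leg, which is $A$ on $V$ and $-\bar A$ on $\overline V$.
The \underline{correlation} of legs $i$ and $j$ of $T$ is the real number
$$
\omega(i,j)=\sum_A\langle A_iA_jT,T\rangle.
$$
The \underline{density} of an interval of $j$ cyclically consecutive legs is the operator $\rho$ obtained from the projection onto $\bbC T$ by tracing out all the other legs.
\end{defn}

The density $\rho$ has trace one and lies in $\jw{j}\cQ_j\jw{j}$.
Thus $\rho=\jw{j}/d_j$ whenever $j<m$.

\begin{lem}\label{lem:TLCorrelations}
For $2\leq j<m$, the two end legs of an interval of $j$ legs have correlation $\tau_j\geq 0$, which depends only on $j$.
Moreover, $\tau_2=1/N$.
\end{lem}
\begin{proof}
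Set $\psi_k=d_k^{-1}\sum_A\Tr(\jw{k}(A_1+\cdots+A_k)^2)$.
The characters of $V$ and $\overline V$ at $e^{isA}$ are both $N-s^2/2+O(s^3)$.
By the Temperley-Lieb fusion rules, the character of $\jw{k}$ is $C_k(N)-C_k'(N)s^2/2+O(s^3)$ for either shading.
Writing $N=2\cosh t$, we get
$$
\psi_k=(N^2-1)\frac{C_k'(N)}{C_k(N)}=(N^2-1)\,\frac{(k+1)\coth((k+1)t)-\coth t}{2\sinh t}.
$$
Tracing out an end leg of $\jw{k}/d_k$ gives $\jw{k-1}/d_{k-1}$, so expanding the squares shows $2\tau_j=\psi_j-2\psi_{j-1}+\psi_{j-2}$.
This is non-negative because $x\coth x$ is convex.
Finally, $\psi_0=0$, $\psi_1=N-1/N$, and $\psi_2=2N$.
\end{proof}

To control longer intervals, we define constants $\lambda,E>0$ by
$$
\lambda=\frac{2}{N^2-2}
\qquad\text{and}\qquad
E^2=\frac{(N^2-1)^2(N^2-4)}{(N^2-2)(N^4-3N^2+1)}.
$$
We write $\|\cdot\|_2$ for the Hilbert-Schmidt norm.

\begin{lem}\label{lem:Estimate}
Let $j\in\{m,m+1\}$, and number the legs of an interval $1,\dots,j$.
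If $\rho$ is its density, then
$$
|\omega(1,j)-\lambda\,\omega(2,j)|\leq E\,d_{j-2}^{1/2}\,\|\rho\|_2.
$$
\end{lem}
\begin{proof}
Define $X_A=\jw{2}(A_1-\lambda A_2)\jw{2}$ on the first two legs, and $Y_A=\jw{j-2}A_j\jw{j-2}$ on the remaining legs.
Since $\rho$ is supported under $\jw{2}\otimes\jw{j-2}$,
$$
\omega(1,j)-\lambda\,\omega(2,j)=\sum_A\Tr(\Theta(X_A)Y_A),
\qquad\text{where } \Theta(X)=\Tr_{1,2}(\rho(X\otimes 1)).
$$
Subscripts on $\Tr$ indicate the legs which are traced out.

Let $e=1-\jw{2}$, so that $(A_1+A_2)e=0$, $eA_2e=0$, and $\Tr_1(e)=1/N$.
These give
$$
\Tr_1(\jw{2}A_1\jw{2})=\frac{2}{N}A_2,
\qquad
\Tr_1(\jw{2}A_2\jw{2})=\Big(N-\frac2N\Big)A_2,
$$
and $\|\jw{2}A_1\jw{2}\|_2^2=\|\jw{2}A_2\jw{2}\|_2^2=N-2/N$.
By the choice of $\lambda$, we have $\Tr_1(X_A)=0$.
In particular, $X_A$ is orthogonal to $\jw{2}A_2\jw{2}$, and so
$$
\|X_A\|_2^2=(1-\lambda^2)\Big(N-\frac{2}{N}\Big)=\frac{N(N^2-4)}{N^2-2}.
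$$

The $2j$ legs of $\rho$ have the cyclic order $j',\dots,2',1',1,2,\dots,j$.
The map $\Theta$ is the rotation of $\rho$ whose inputs are the four consecutive legs $2',1',1,2$.
Hence $\Theta$ belongs to $\cQ_\bullet$, and $\|\Theta\|_2=\|\rho\|_2$.
As a vector on these four legs, $X_A$ is killed by the two outer caps because $X_A=\jw{2}X_A\jw{2}$, and by the middle cap because $\Tr_1(X_A)=0$.
So $X_A$ is in the range of $\jw{4}$.
By Lemma \ref{lem:NotFour} and Equation \eqref{eq:Minimal}, $\jw{4}\Theta^*\Theta\jw{4}=\theta\jw{4}$ for a scalar $\theta$, and taking traces gives $\theta\leq \|\rho\|_2^2/d_4$.
Therefore
$$
\sum_A\|\Theta(X_A)\|_2^2\leq \frac{\|\rho\|_2^2}{d_4}\,(N^2-1)\,\frac{N(N^2-4)}{N^2-2}.
$$
We also have $\sum_A\|Y_A\|_2^2\leq\sum_A\Tr(\jw{j-2}A_j^2)=(N-1/N)d_{j-2}$.
Since $d_4=N^4-3N^2+1$, the Cauchy-Schwarz inequality gives the result.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:OneLevel}]
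Complementary intervals have densities with the same non-zero eigenvalues.
So an interval of $m+1$ legs has $\|\rho\|_2^2=1/d_{m-1}$, and for it the bound in Lemma \ref{lem:Estimate} equals $E$.
Tracing out one leg multiplies $\|\cdot\|_2^2$ by at most $N$.
So an interval of $m$ legs satisfies
$$
d_{m-2}\|\rho\|_2^2\leq \frac{Nd_{m-2}}{d_{m-1}}=1+\frac{d_{m-3}}{d_{m-1}}\leq\frac54<\Big(\frac98\Big)^2.
$$
By Lemmas \ref{lem:TLCorrelations} and \ref{lem:Estimate}, the end legs of any interval of $m$ legs have correlation at least $\lambda\tau_{m-1}-\frac98E\geq-\frac98E$.
Applying Lemma \ref{lem:Estimate} again, the end legs of any interval of $m+1$ legs have correlation at least $-\frac98\lambda E-E$.

Since $T$ is fixed by $U_N$, we have $\sum_{j=1}^{2m}A_jT=0$.
Joining leg $1$ to each other leg by a shortest interval, we obtain
\begin{align*}
0=\sum_{j=1}^{2m}\omega(1,j)
&=N-\frac1N+2\sum_{j=2}^{m-1}\tau_j+\omega(1,m)+\omega(1,m+1)+\omega(1,m+2)\\
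&\geq N+\frac1N-\Big(\frac98(2+\lambda)+1\Big)E.
\end{align*}
As $\lambda\leq 2/7$, this gives $N+1/N\leq \frac{25}{7}E$.
The denominator of $E^2$ exceeds its numerator by $N^4-2N^2+2$, so $E<1$, which rules out $N\geq 4$.
When $N=3$, we have $E^2=64/77$, and
$$
\Big(\frac{25}{7}\Big)^2\cdot\frac{64}{77}=\frac{40000}{3773}<11<\Big(\frac{10}{3}\Big)^2,
$$
which is again a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The 2-category of regions}\label{sec:Regions}

\begin{assumption}
From now until the proof of Theorem \ref{thm:Main}, we assume $U_N\subseteq G\subseteq U_N^+$ and $\cP(G)=\cI_D$.
\end{assumption}

A standard path meets the levels in their natural order.
We now allow paths to meet them in any order which the crossings in $\cI_D$ can produce.

\begin{defn}
Write $i\prec j$ if $j-i\in D\setminus\{0\}$.
This is a strict partial order on $\bbZ$, since $D$ is closed under addition.
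Two distinct levels $i,j$ are \underline{comparable} if $i\prec j$ or $j\prec i$, and \underline{independent} otherwise.

Let $I_h=\{i\in\bbZ\mid i<h\}$.
A \underline{region} is a subset $I\subset\bbZ$ which is downward closed for $\prec$ and differs from $I_0$ in finitely many elements.
If $I$ and $I\cup\{i\}$ are distinct regions, we join them by an edge of level $i$, and we say $i$ is \underline{active} at both.
A \underline{path} is a walk in this graph, where adding an element is a step up and removing one is a step down.
We define $V^\alpha$ and pairings as before.
\end{defn}

We identify the standard paths with the paths from $I_0$ which only visit the regions $I_h$.
The level $i$ is active at a region $I$ if and only if $I$ contains every $j\prec i$ and no $j\succ i$.
Thus a step whose level is independent of $i$ does not change whether $i$ is active.

\begin{defn}
A pairing is \underline{admissible} if the two steps of each block have the same level, and blocks of levels $i,j$ with $|i-j|\in D$ never cross.
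For paths $\alpha,\beta$ with the same endpoints, $\cU(\alpha,\beta)$ is the span of the $\xi_p$ for the admissible pairings $p$ from $\alpha$ to $\beta$.
\end{defn}

Admissible pairings are closed under juxtaposition and reflection.
They are also closed under composition, since strings which are disjoint in two diagrams remain disjoint when we stack the diagrams.
On standard loops, the admissible pairings are exactly those in $\cI_D$.

\begin{lem}\label{lem:Embed}
For every loop $\alpha$ at $I_0$, there is a standard loop $\alpha'$ and an admissible pairing $c$ from $\alpha$ to $\alpha'$ such that $c^*c$ is the identity pairing.
In particular, $\cU(\alpha,\alpha')$ contains an isometry.
\end{lem}
\begin{proof}
We build $c$ from two kinds of moves.
The first inserts $\sigma\bar\sigma$ into a path by nested cups.
The second replaces an ascending subpath by another with the same endpoints, by permuting the steps.
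Two levels which occur in opposite orders in these subpaths are independent, so this move is admissible.
Each move has its reflection as a left inverse.

Whenever $I\subseteq J$ are regions, there is an ascending path from $I$ to $J$, which adds the elements of $J\setminus I$ in increasing order.
Choose $h$ such that $I_{-h}\subseteq J\subseteq I_h$ for all regions $J$ on $\alpha$, and let $\sigma_J:I_{-h}\to J$ and $\pi_J:J\to I_h$ be these ascending paths.
Insert $\bar\sigma_J\sigma_J$ at every visit of $\alpha$ to a region $J$, including the two ends.
The result consists of $\bar\sigma_{I_0}$, followed by one loop $\sigma\bar\sigma'$ for each step of $\alpha$, followed by $\sigma_{I_0}$.
Here $\sigma$ and $\sigma'$ ascend from $I_{-h}$ to the upper region $J$ of that step.
Insert $\pi_J\bar\pi_J$ between $\sigma$ and $\bar\sigma'$, and then rearrange each of $\sigma\pi_J$ and $\sigma'\pi_J$ in increasing order.
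The resulting loop is standard.
\end{proof}

\begin{defn}
For paths $\alpha,\beta:I\to J$, let $\cG(\alpha,\beta)$ be the space of linear maps $X:V^\alpha\to V^\beta$ such that
$$
b\,(1_\sigma\otimes X\otimes 1_\pi)\,a\in \Hom_G(\alpha',\beta')
$$
for all paths $\sigma:I_0\to I$ and $\pi:J\to I_0$, all standard loops $\alpha',\beta'$, and all $a\in\cU(\alpha',\sigma\alpha\pi)$ and $b\in \cU(\sigma\beta\pi,\beta')$.
\end{defn}

\begin{prop}\label{prop:Extension}
\mbox{}
\begin{enumerate}[(1)]
\item
The spaces $\cG(\alpha,\beta)$ contain $\cU(\alpha,\beta)$, consist of $U_N$-intertwiners, and are closed under composition, tensor product, and adjoint.
\item
For standard loops, $\cG(\alpha,\beta)=\Hom_G(\alpha,\beta)$.
\item
If $p$ is a pairing and $\xi_p$ lies in $\cG$, then $p$ is admissible.
\item
The spaces $\cG$ and $\cU$ agree on paths which only use one given edge.
\end{enumerate}
\end{prop}
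\begin{proof}
(1) Since $\cI_D=\cP(G)$, we have $\cU\subseteq\cG$.
Closure under adjoints and under tensoring with identities is immediate from the definition.
For composition, insert $c^*c=1$ between the two factors, where $c$ is an isometry in $\cU$ from the middle loop $\sigma\beta\pi$ to a standard loop.
Closure under tensor products follows.
Using such isometries on both sides, we can write $1_\sigma\otimes X\otimes 1_\pi$ as a product of $U_N$-intertwiners, so $X$ is one too.

(2) Taking $\sigma,\pi$ empty and $a,b$ identities gives one inclusion.
Conversely, let $X\in\Hom_G(\alpha,\beta)$.
Now $\sigma$ and $\pi$ are loops, so there are isometries $c,c'$ in $\cU$ from them to standard loops.
Then
$$
b(1\otimes X\otimes 1)a=\big[b(c^*\otimes 1\otimes c'^*)\big]\,(1\otimes X\otimes 1)\,\big[(c\otimes 1\otimes c')a\big]
$$
is a product of three $G$-intertwiners between standard loops.

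(3) Bend $p$ into a pairing of a loop, and surround it by nested cups to get a pairing $q$ of a loop at $I_0$.
Then $\xi_q$ lies in $\cG$.
With $c$ as in Lemma \ref{lem:Embed}, part (2) shows that $cq\in\cP(G)=\cI_D$.
Hence $q=c^*(cq)$ is admissible, and so is $p$.

(4) If $0\notin D$, then all pairings of such paths are admissible, and we use Schur-Weyl duality.
If $0\in D$, then $\xi_{p_\times}$ is not in $\cG$ by (3), and we use Proposition \ref{prop:OneLevel}.
\end{proof}

After adding direct sums and subobjects, $\cU$ and $\cG$ become semisimple C*-2-categories with duals, whose objects are the regions.
We multiply 1-morphisms from left to right, in the same way as paths.
Each 1-morphism $y$ has an underlying representation of $U_N$, whose dimension we denote by $d(y)$.

\begin{defn}
A \underline{letter} of level $i$ is a simple summand, other than an identity, of a path which only uses one edge of level $i$.
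When $i$ is active at $I$, let $s$ be the step of level $i$ leaving $I$.
Let $\cA_i=\cA_i(I)$ be the tensor category generated by $s\bar s$, and define $\ad_i\in\cA_i$ by $s\bar s=1\oplus\ad_i$.
\end{defn}

By Proposition \ref{prop:Extension}(4), these notions are the same in $\cU$ and in $\cG$.
If $0\notin D$, the letters are the non-trivial irreducible representations of $U_N$ on which the center acts with weight $0$ or $\pm1$, and $\cA_i=\Rep(PU_N)$.
If $0\in D$, the letters are the $\jw{k}$ with $k\geq 1$, and $\cA_i$ is the even part of Temperley-Lieb.
The following facts hold in both cases.

\begin{facts}\label{facts:Letters}
\mbox{}
\begin{enumerate}[(1)]
\item
Every letter $y$ has $d(y)>1$, so $y\bar y$ contains a letter.
\item
Every letter in $\cA_i$, together with its dual, generates $\cA_i$.
\item
The letters in $\cA_i$ have unbounded dimensions.
\item
The only letter in $\cA_i$ which restricts to the adjoint representation of $SU_N$ is $\ad_i$.
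\end{enumerate}
\end{facts}

\begin{defn}
A \underline{word} is a product of composable letters, and its length is the number of letters.
A sequence of levels is \underline{reduced} if between any two occurrences of a level $i$ there is a level comparable to $i$.
A word is reduced if its sequence of levels is.
For a word $a$, we write $(i,a,j)$ for the sequence consisting of $i$, the levels of $a$, and $j$, and we use $(i,a)$ and $(a,j)$ similarly.
\end{defn}

Two adjacent letters of independent levels can be \underline{swapped}.
Indeed, the flip of the two underlying paths is an admissible pairing, and it restricts to an isomorphism $yy'\cong y'y$, where each letter is moved to the parallel edge if necessary.
Swapping preserves reduced sequences.
So does attaching, at either end, a level comparable to the level at that end.

\begin{lem}\label{lem:Decompose}
In $\cU$, every path is a direct sum of reduced words.
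\end{lem}
\begin{proof}
A path is a word.
If a word is not reduced, it has two letters of the same level $i$ such that all levels between them are independent of $i$.
Make them adjacent by swaps, and decompose their product into letters and identities.
This writes the word as a sum of shorter words.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Spreading and rotating crossings}\label{sec:Crossings}

We will show that reduced words are simple in $\cG$.
All morphisms in the next three lemmas, and in the subsection which follows them, are taken in $\cG$.

\begin{defn}
Let $a:I\to J$ be a simple 1-morphism.
If $i$ is active at $I$, we call $a$ \underline{left $i$-free} when $a\bar a$ contains no letter of $\cA_i(I)$.
If $j$ is active at $J$, we call $a$ \underline{right $j$-free} when $\bar a$ is left $j$-free.
\end{defn}

\begin{lem}\label{lem:Free}
Let $y$ be a letter of level $i$ or an identity, ending at the source of $a\neq 0$.
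\begin{enumerate}[(1)]
\item
If $a$ is left $i$-free, then $ya$ is simple, and it determines $y$ up to isomorphism.
\item
If $y$ is a letter, then $ya$ is not left $i$-free.
\end{enumerate}
The mirror statements hold on the right.
\end{lem}
\begin{proof}
For (1), Frobenius reciprocity gives
$$
\dim\Hom(ya,y'a)=\dim\Hom(\bar y'y,a\bar a)=\dim\Hom(\bar y'y,1)=\dim\Hom(y,y').
$$
For (2), $ya\bar a\bar y$ contains $y\bar y$, which contains a letter.
\end{proof}

The next lemma turns one crossing into a full family of them.

\begin{lem}\label{lem:Spread}
Let $a$ be left $i$-free and right $j$-free.
Suppose $\Hom(za,az')\neq 0$ for a letter $z\in\cA_i$ and an object $z'\in\cA_j$.
Then there is a bijection $\phi$ from the letters of $\cA_i$ to the letters of $\cA_j$, up to isomorphism, such that
\begin{equation}\label{eq:Crossing}
xa\cong a\phi(x)\qquad\text{for every letter } x\in\cA_i.
\tag{X}
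\end{equation}
\end{lem}
\begin{proof}
Let $\Sigma$ be the set of simple $x\in\cA_i$ such that $xa\cong ax'$ for some simple $x'\in\cA_j$.
By Lemma \ref{lem:Free}, a simple $x$ lies in $\Sigma$ as soon as $\Hom(xa,ax')\neq 0$ for some object $x'\in\cA_j$.
In particular, $z\in\Sigma$.
If $x_1,x_2\in\Sigma$, then $x_1x_2a\cong ax_1'x_2'$, so every simple summand of $x_1x_2$ is in $\Sigma$.
If $x\in\Sigma$, then $\Hom(a\bar x',\bar xa)\cong\Hom(xa,ax')\neq 0$, so $\bar x\in\Sigma$.
By (2) of Facts \ref{facts:Letters}, $\Sigma$ contains all simple objects of $\cA_i$.
The objects $x$ and $x'$ determine each other and have the same dimension, so letters correspond to letters.
The mirror argument shows that every letter of $\cA_j$ occurs.
\end{proof}

\begin{defn}
A \underline{crossing} of length $\ell$ is a reduced sequence $(i,a,j)$, where $a$ is a word of length $\ell$, $i$ is active at its source, $j$ is active at its target, and Relation \eqref{eq:Crossing} holds for a bijection $\phi$.
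We write $F(\ell)$ for the following statement:
\begin{quote}
Every reduced word $a$ of length at most $\ell$ is simple.
It is left $i$-free whenever $i$ is active at its source and $(i,a)$ is reduced, and it is right $j$-free whenever $j$ is active at its target and $(a,j)$ is reduced.
\end{quote}
\end{defn}

Note that $F(0)$ holds trivially, and that $(j,\bar a,i)$ is a crossing whenever $(i,a,j)$ is.

\begin{lem}\label{lem:Rotate}
Assume $F(\ell)$, where $\ell\geq 1$, and let $(i,a,j)$ be a crossing of length $\ell$.
Write $a=ya_1=a_2y'$, where the letters $y$ and $y'$ have levels $p$ and $r$.
Then
\begin{enumerate}[(1)]
\item
$p$ is comparable to $i$, and $r$ is comparable to $j$,
\item
$d(y)=d(y')$, and
\item
$(p,a_1x',r)$ is a crossing of length $\ell$ for every letter $x'\in\cA_j$.
\end{enumerate}
\end{lem}
\begin{proof}
Fix a letter $x'\in\cA_j$, and let $x\in\cA_i$ be the letter with $xa\cong ax'$.

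(1) We have $p\neq i$ because $(i,a)$ is reduced.
Suppose $p$ and $i$ are independent.
Swapping $x$ and $y$ gives $y(xa_1)\cong y(a_1x')$.
Both $(i,p,a_1,j)$ and $(p,i,a_1,j)$ are reduced.
So by $F(\ell)$, the words $xa_1$ and $a_1x'$ are left $p$-free, and $a_1x'$ is also left $i$-free.
By Frobenius reciprocity, $\Hom(xa_1,t\,a_1x')\neq 0$ for some simple summand $t$ of $\bar yy$.
Both sides are simple, so $xa_1\cong t\,a_1x'$.
Since $xa_1$ is left $p$-free, Lemma \ref{lem:Free}(2) forces $t=1$.
But then $a_1x'\cong xa_1$ is not left $i$-free, a contradiction.
The claim about $r$ follows by taking duals.

(2) Set $b=xa_2$ and $c=a_1x'$.
These are reduced words of length $\ell$, and
$$
by'\cong yc.
$$
The sequences $(b,r)=(i,a)$ and $(p,c)=(a,j)$ are reduced.
By (1), $(p,b,r)$ and $(p,c,r)$ are reduced as well.
Hence by $F(\ell)$, each of $b$ and $c$ is left $p$-free and right $r$-free.
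Rotating the isomorphism above gives a non-zero morphism between $\bar yb$ and $c\bar y'$.
These are simple by Lemma \ref{lem:Free}, so
$$
\bar yb\cong c\bar y'.
$$
Thus $d(b)d(y')=d(y)d(c)$ and $d(y)d(b)=d(c)d(y')$, which imply $d(y)=d(y')$.

(3) Combining the two isomorphisms, we get $\bar yyc\cong \bar yby'\cong c\bar y'y'$.
Since $\bar yy$ contains a letter, Lemma \ref{lem:Spread} applies to $c$.
\end{proof}

\begin{cor}\label{cor:Long}
If $\ell\geq 2$ and $F(\ell)$ holds, there is no crossing of length $\ell$.
\end{cor}
\begin{proof}
Apply part (2) of Lemma \ref{lem:Rotate} to the crossings $(p,a_1x',r)$ from part (3).
Since $a_1$ is not empty, every letter $x'\in\cA_j$ has the same dimension as the first letter of $a_1$.
This contradicts (3) of Facts \ref{facts:Letters}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Short crossings are pairings}

\begin{lem}\label{lem:LengthZero}
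There is no crossing of length $0$.
\end{lem}
\begin{proof}
Such a crossing consists of levels $i\neq j$, active at the same region, with $\ad_i\cong\phi(\ad_i)$.
By (4) of Facts \ref{facts:Letters}, $\phi(\ad_i)=\ad_j$.
Let $s_i$ and $s_j$ be the steps of these levels which leave the region.
There is a unique pairing $q$ from $s_i\bar s_i$ to $s_j\bar s_j$ with two through strings.
The map $\xi_q$ sends the cup to the cup and $\ad_i$ onto $\ad_j$.
The first of these components lies in $\cU$.
By Schur's lemma for $U_N$, the second is a multiple of our isomorphism.
So $\xi_q$ lies in $\cG$.
But $q$ joins steps of different levels, which contradicts Proposition \ref{prop:Extension}(3).
\end{proof}

\begin{lem}\label{lem:LengthOne}
If $F(1)$ holds, there is no crossing of length $1$.
\end{lem}
\begin{proof}
If there is one, Lemma \ref{lem:Rotate} gives a crossing $(p,\ad_j,p)$ with $p$ comparable to $j$.
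Set $x=\ad_p$, $y=\ad_j$, and $z=\phi(x)\in\cA_p$, and choose a unitary $R:xy\to yz$ in $\cG$.
Its rotation $\widetilde R:\bar yx\to z\bar y$ is a non-zero morphism between simple 1-morphisms, so it is a multiple of a unitary.
In orthonormal bases, $\widetilde R$ has the same entries as $R$.
Its columns are indexed by the two left tensor factors of $R$, and its rows are indexed by the two right factors.
Hence the equations $\widetilde R^*\widetilde R=\mu$ and $\widetilde R\widetilde R^*=\mu$ say that
\begin{equation}\label{eq:Biunitary}
\begin{aligned}
\Tr\big(R(K\otimes 1)R^*(L\otimes 1)\big)&=\mu\Tr(K)\Tr(L),\\
\Tr\big(R(1\otimes K)R^*(1\otimes L)\big)&=\mu\Tr(K)\Tr(L)
\end{aligned}
\end{equation}
for all linear operators $K,L$ on the relevant factors.

Let $h\in\mathfrak{su}_N$, which acts with trace zero in every representation.
On the space underlying $yz$, consider the skew-adjoint operators
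$$
K_1=R(h\otimes 1)R^*,\qquad K_2=R(1\otimes h)R^*,\qquad L_1=h\otimes 1,\qquad L_2=1\otimes h.
$$
For the Hilbert-Schmidt inner product, $K_1\perp K_2$ and $L_1\perp L_2$.
By Equation \eqref{eq:Biunitary}, also $K_1\perp L_1$ and $K_2\perp L_2$.
Since $R$ is a $U_N$-intertwiner, $K_1+K_2=L_1+L_2$.
Thus $K_1-L_2=L_1-K_2$ is orthogonal to itself, so $K_1=L_2$ and $K_2=L_1$.

This means $R$ is an intertwiner for $SU_N\times SU_N$, where one factor acts on $x$ and $z$, and the other acts on $y$.
So $z$ restricts to the adjoint representation, and we may take $z=x$ by (4) of Facts \ref{facts:Letters}.
By Schur's lemma, $R$ is a multiple of the flip.
It follows that the flip
$$
(1\oplus\ad_p)(1\oplus\ad_j)\longrightarrow(1\oplus\ad_j)(1\oplus\ad_p)
$$
lies in $\cG$, since its other three components lie in $\cU$.
This flip is $\xi_q$ for a pairing $q$ in which blocks of the comparable levels $p$ and $j$ cross.
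Again, this contradicts Proposition \ref{prop:Extension}(3).
\end{proof}

\begin{thm}\label{thm:Simple}
Every reduced word is simple in $\cG$.
\end{thm}
\begin{proof}
We assume $F(\ell)$ and prove $F(\ell+1)$.
Let $ay$ be a reduced word, where $a$ has length $\ell$ and $y$ is a letter of level $j$.
Since $a$ is right $j$-free, $ay$ is simple.
Suppose $(i,a,j)$ is reduced, but $ay\bar y\bar a$ contains a letter $z\in\cA_i$.
Then $\Hom(za,ay\bar y)\neq 0$, and $a$ is left $i$-free by $F(\ell)$.
By Lemma \ref{lem:Spread}, $(i,a,j)$ is a crossing of length $\ell$.
This is impossible by Lemmas \ref{lem:LengthZero} and \ref{lem:LengthOne} and Corollary \ref{cor:Long}.
Hence $ay$ is left $i$-free.
Freeness on the right follows by taking duals.
\end{proof}

We now have everything needed to answer Question \ref{quest:Main}.

\begin{proof}[Proof of Theorem \ref{thm:Main}]
Let $U_N\subseteq G\subseteq U_N^+$.
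By Theorem \ref{thm:MW} and Proposition \ref{prop:Periodic}, we may assume $\cP(G)=\cI_D$.
Let $\alpha$ be a standard loop, and decompose it in $\cU$ as a sum of reduced words by Lemma \ref{lem:Decompose}.
A non-empty reduced word is simple in $\cG$ and has dimension greater than one, so it receives no non-zero morphism from the identity.
Hence $\cG(\emptyset,\alpha)=\cU(\emptyset,\alpha)$.
By Proposition \ref{prop:Extension}(2), $\Fix_G(\alpha)$ is spanned by pairings, and so $G$ is easy.

Thus $G=G_{\cP(G)}$, and the map $G\mapsto \cP(G)$ is injective.
Its image is as stated by Lemma \ref{lem:Distinct}, together with the fact that $p_\times\in\cP(G)$ when $N=2$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Generating $U_N^+$, and quantum groups containing $SU_N$}

\begin{proof}[Proof of Corollary \ref{cor:Generation}]
The quantum group $G$ generated by $H$ and $U_N$ has as intertwiners the maps which intertwine both.
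So $\cP(G)$ is the set of pairings which are intertwiners for $H$.
By Theorem \ref{thm:Main}, $G=U_N^+$ if and only if $\cP(G)=\cI_{\bbN_0}$.

Let $q$ be the pairing which flips $(u\bar u)(\bar uu)$ to $(\bar uu)(u\bar u)$.
Its only crossings are between levels $0$ and $-1$, so $q\in\cI_D$ if and only if $1\notin D$.
Every $\cS_w$ contains $p_\times$, and a subsemigroup which contains $0$ and $1$ equals $\bbN_0$.
Hence $\cI_{\bbN_0}$ is the only category of pairings which contains neither $p_\times$ nor $q$.
Finally, $\xi_{p_\times}$, viewed as an endomorphism of $u\bar uu$, is an intertwiner for $H$ exactly when the first relation holds, and $\xi_q$ is one exactly when the second relation holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:SU}]
Define $G'\supseteq G$ by setting $\Hom_{G'}(\alpha,\beta)=\Hom_G(\alpha,\beta)$ when $\alpha$ and $\beta$ end at the same height, and $\Hom_{G'}(\alpha,\beta)=0$ otherwise.
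These maps intertwine $SU_N$ and the center of $U_N$, so $U_N\subseteq G'$, and $G'$ is easy by Theorem \ref{thm:Main}.
Since $\End_{G'}(\alpha)=\End_G(\alpha)$, irreducible representations of $G'$ remain irreducible on $G$.
Thus $\Fix_G(\alpha)$ is the sum of those one dimensional $G'$-subrepresentations of $\alpha$ which become trivial on $G$.
As $G\neq G'$, some path which is not a loop has such a subrepresentation.

Suppose $\cP(G')=\cI_D$.
Then $\End_{G'}(\alpha)=\cU(\alpha,\alpha)$.
By Lemma \ref{lem:Decompose} and Theorem \ref{thm:Simple}, the irreducible summands of a path which is not a loop are non-empty reduced words, and none of these has dimension one.

Hence $\cP(G')=\cS_w$ for some $w$.
Between paths ending at the same height $h$, the intertwiners of $G'$ are those of $U_N^w$, acting as in Proposition \ref{prop:Periodic}.
The center of the $r$-th factor acts with weight equal to the signed number of levels congruent to $r$ between heights $0$ and $h$.
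These $w$ weights differ from each other by at most one.
If there is a one dimensional subrepresentation, they are all multiples of $N$, and so they are equal.
It follows that every one dimensional representation of $G'$ is a power of $\Delta_w$.
The powers which become trivial on $G$ form a non-trivial group, generated by some $\Delta_w^n$ with $n\geq 1$.
Therefore $G$ is the subgroup of $G'$ defined by $\Delta_w^n=1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
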